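\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\CLS}{\mathsf{CLS}}
\newcommand{\CPLS}{\mathsf{CPLS}}
\newcommand{\Team}{\textnormal{\textsc{TeamNash}}}
\newcommand{\MM}{\textnormal{\textsc{MinmaxKKT}}}
\newcommand{\EoL}{\textnormal{\textsc{End-of-Line}}}
\newcommand{\CI}{\textnormal{\textsc{Coloured-Iter}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\blk}[1]{\langle #1\rangle}
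\DeclareMathOperator{\step}{step}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
{\LARGE The Complexity of Two-Team Polymatrix Games\\[1mm]
with One Coordination Edge per Team}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent\small
{\bf Abstract.}~
A polymatrix game in which every edge is zero-sum can be solved by linear programming. We determine what happens when the players, who have two actions each, form two teams, and a single coordination edge is added inside each team. Finding a Nash equilibrium then becomes complete for $\PPAD\cap\CPLS$. Here $\CPLS$ is coloured polynomial local search, a class that comes from bounded arithmetic. Relative to oracles, this intersection lies strictly between $\CLS$ and $\PPAD$. The core of the proof settles the complexity of minmax optimization in the plane: finding a stationary point of $\min_{x\in[0,1]}\max_{y\in[0,1]}f(x,y)$ for smooth $f$ is also $\PPAD\cap\CPLS$-complete. This is the counterpart, for gradient descent-ascent in two variables, of the theorem that gradient descent is complete for $\PPAD\cap\PLS$. We also show that the game is $\CLS$-complete when both coordination edges lie in the same team, and solvable in polynomial time when there is only one.
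\end{quote}

\section{Introduction}

Computing a Nash equilibrium is $\PPAD$-hard in general \cite{DGP09,CDT09}, and zero-sum games are the main exception. The exception extends to networks. If the players sit on the vertices of a graph and play a zero-sum game along each edge, then an equilibrium can be found by linear programming \cite{DP09,CD11}. Cai and Daskalakis~\cite{CD11} considered such polymatrix games with \emph{teams}, where teammates play coordination games and opponents play zero-sum games. They proved that three teams suffice for $\PPAD$-hardness.

\paragraph{Two-Team Polymatrix Games:}
Hollender, Maystre and Nagarajan~\cite{HMN24} proved that the two-team problem is $\CLS$-hard, and that it is $\CLS$-complete if one team has no coordination edges. When both teams have such edges, the problem was recently shown to be $\PPAD$-complete by Bernasconi et al.~\cite{BCCH26} and by Anagnostides et al.~\cite{APSY26}. In all of these constructions the amount of coordination grows with the instance: there are many coordination edges, or the teammates have many actions. They do not tell us where tractability ends, or what kind of hardness appears first.

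\paragraph{Connections to Minmax Optimization in the Plane:}
Equilibria of two-team games are stationary points, or KKT points, of minmax problems with product constraints. Bernasconi and Castiglioni~\cite{BC26} proved that finding such points is $\PPAD$-complete when the dimension is part of the input, answering a question left open by Daskalakis, Skoulakis and Zampetakis~\cite{DSZ21}. For the two closest problems, the full complexity is already present in the plane. Finding a Brouwer fixed point in the square is $\PPAD$-complete \cite{CD09}, and finding a KKT point of a minimization problem on the square is complete for $\CLS=\PPAD\cap\PLS$ \cite{FGHS23}. For minmax problems on the square, with one variable per player, Kalavasis et al.~\cite{KPSZ26} recently proved $\CLS$-hardness. This leaves the problem between $\CLS$ and $\PPAD$. We will see that the two gaps are the same gap, and we ask:
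\begin{center}
\emph{What is the complexity of a zero-sum game in which each side\\ has a single source of nonconvexity?}
\end{center}

\subsection{Our Contributions}

The answer involves the class $\CPLS$ of Kraj\'{\i}\v{c}ek, Skelley and Thapen~\cite{KST07}. Our results concern exact equilibria, or accuracies $\eps$ given in binary.

\begin{theorem}[Informal]\label{thm:minmax}
Finding an $\eps$-KKT point of $\min_{x\in[0,1]}\max_{y\in[0,1]}f(x,y)$ for a smooth function $f$ is $\PPAD\cap\CPLS$-complete.
\end{theorem}

\begin{theorem}[Informal]\label{thm:games}
Finding a Nash equilibrium of a two-team zero-sum polymatrix game with two actions per player and at most two coordination edges has the following complexity.
\begin{center}\upshape
\begin{tabular}{ll}
\toprule
Coordination edges & Complexity\\
\midrule
at most one & polynomial time\\
two, in the same team & $\CLS$-complete\\
one in each team & $\PPAD\cap\CPLS$-complete\\
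\bottomrule
\end{tabular}
\end{center}
\end{theorem}

The last row and Theorem~\ref{thm:minmax} are our main results. We know of no earlier natural complete problem for $\PPAD\cap\CPLS$. The games are explicit instances, given by $2\times2$ payoff matrices and containing no circuits. The middle row strengthens the main theorem of \cite{HMN24} from polynomially many coordination edges to two, which is optimal by the first row unless $\CLS$ is easy. The two theorems are linked by a general equivalence: for a fixed number of coordination edges, each edge has exactly the power of one variable of an arbitrary smooth objective (Lemmas~\ref{lem:stage3} and~\ref{lem:game-to-minmax}).

\paragraph{The meaning of $\PPAD\cap\CPLS$-completeness.}
In ordinary local search, one can check efficiently whether a state is feasible. In coloured local search, feasibility is a $\mathsf{coNP}$ property, and the \emph{colours} of a state are the witnesses to its infeasibility. The class $\CPLS$ captures the $\mathsf{NP}$ search problems that are provably total in the theory $T^2_2$ \cite{KST07}, one level above the theory $T^1_2$ that corresponds to $\PLS$.

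We have $\CLS\subseteq\PPAD\cap\CPLS\subseteq\PPAD$, and known results imply that both inclusions are strict in the black-box model. In that model $\PPAD\not\subseteq\CPLS$, by lower bounds for the pigeonhole principle \cite{PBI93,KPW95}, and $\CPLS\not\subseteq\PLS$; see \cite{KT22} for both facts. Moreover, black-box $\PLS$ corresponds to resolution refutations of polylogarithmic width \cite{BKT14}. A resolution refutation of the conjunction of two formulas on disjoint variables contains a refutation of one of them, so $\PPAD\cap\CPLS\not\subseteq\PLS$ as well. Thus, placing our games in $\CLS$ or proving them $\PPAD$-hard would establish a collapse that fails relative to an oracle.

\subsection{Other Related Work}

\paragraph{Games that are close to zero-sum:}
For bimatrix games, the rank of the sum of the payoff matrices plays a role similar to our number of coordination edges. Rank one is tractable \cite{AGMS11} and rank three is $\PPAD$-hard \cite{Meh18}.

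\paragraph{Origins of our techniques:}
The strategy of embedding two instances in one function, so that each hides solutions the other cannot avoid, is due to Fearnley et al.~\cite{FGHS23}. Our construction is different and needs no computer verification. G\"o\"os et al.~\cite{GHJ22} used a pigeonhole instance to merge the paths of a local search instance, and Davis and Robere~\cite{DR23} developed coloured versions of the classes involved. Our merging rule adapts that idea. Viewing a function of two variables as a family of functions of one variable, whose extrema are born and die in pairs, goes back to Cerf~\cite{Cer70}. The windows in our membership proof are the persistence pairs of a one-dimensional map, as described in \cite{BCES24}, and we follow them through exchanges as in \cite{CEM06}. Our reduction to games uses Yarotsky's sawtooth approximation of the square \cite{Yar17} inside a linear program, in the spirit of \cite{BN01,BHH20}. It enforces gates by rapidly decreasing weights, as in \cite{Meh18,FGHS24}, and it ends with the translation from multilinear objectives to games of \cite{HMN24}.

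\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $s_+=\max(s,0)$, and $a=b\pm c$ means $|a-b|\le c$. A quantity is \emph{exponentially bounded} if it is at most $2^{\mathrm{poly}}$ in the input size.

\subsection{Polymatrix games}

In a polymatrix game, each edge of a graph carries a two-player game with rational payoffs. Each player uses one mixed strategy on all her edges and receives the sum of her payoffs. A profile is an \emph{$\eps$-Nash equilibrium} if no player can gain more than $\eps$ by deviating. An exact equilibrium can be computed in polynomial time from an $\eps$-Nash equilibrium, for a suitable $\eps$ of polynomial bit length \cite{EY10}.

\begin{definition}
In a \emph{two-team zero-sum polymatrix game} the players are split into teams $X$ and $Y$. Every edge between the teams is zero-sum. Every edge inside a team is a \emph{coordination edge}, on which both players receive the same payoff. The problem $\Team(d_1,d_2)$ asks for an exact Nash equilibrium of such a game with two actions per player, at most $d_1$ coordination edges in $X$, and at most $d_2$ in $Y$.
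\end{definition}

\subsection{KKT points of minmax problems}

Let $d=d_1+d_2$ be fixed and let $f\colon[0,1]^d\to\R$. The first $d_1$ variables are minimized and the others are maximized. Put $g_i=\partial_if$ for a min-variable and $g_i=-\partial_if$ for a max-variable. A point $p$ is an \emph{$\eps$-KKT point} if, for all $i$,
\[
p_i>0\implies g_i(p)\le\eps\qquad\text{and}\qquad p_i<1\implies g_i(p)\ge-\eps .
\]

\begin{definition}
An instance of $\MM(d_1,d_2)$ consists of $\eps,L>0$ in binary and a Turing machine, with a fixed polynomial time bound, that evaluates $f$ and $\nabla f$ at rational points. A solution is an $\eps$-KKT point, or a pair of points violating one of
\[
\|\nabla f(q)-\nabla f(p)\|\le L\|q-p\|,\qquad
|f(q)-f(p)-\nabla f(p)\cdot(q-p)|\le \tfrac L2\|q-p\|^2 .
\]
The instance is \emph{smooth} if the machine does evaluate a function with $L$-Lipschitz gradient, together with that gradient. A smooth instance has no violating pairs.
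\end{definition}

Fearnley et al.~\cite{FGHS23} proved that $\MM(2,0)$ is $\CLS$-hard on smooth instances.

We build smooth functions from the quadratic B-spline
\[
\beta(s)=\tfrac12\Big[(s+\tfrac32)_+^2-3(s+\tfrac12)_+^2+3(s-\tfrac12)_+^2-(s-\tfrac32)_+^2\Big].
\]
The \emph{spline of mesh $\rho$} of a function $g$ is $\hat g(p)=\sum_{q\in\Z^d}g(\rho q)\prod_i\beta(p_i/\rho-q_i)$. Its gradient is $O(\|g\|_\infty/\rho^2)$-Lipschitz. The function $\beta$ vanishes outside $(-\frac32,\frac32)$, and $\beta'(s)=\beta_1(s+\frac12)-\beta_1(s-\frac12)$, where $\beta_1(s)=(1-|s|)_+$. Both $\beta$ and $\beta_1$ are nonnegative, and the integer translates of each sum to $1$. Summation by parts therefore gives:
\begin{enumerate}[label=(S)]
\item $\partial_i\hat g(p)$ is a convex combination of difference quotients of $g$ in direction $i$, taken between adjacent grid points at $\ell_\infty$-distance less than $2\rho$ from $p$.
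\end{enumerate}

\subsection{The classes \texorpdfstring{$\PPAD$ and $\CPLS$}{PPAD and CPLS}}

An instance of $\EoL$ is a directed graph on $[N]$, given by successor and predecessor circuits. All in-degrees and out-degrees are at most one, and vertex $1$ has out-degree one and in-degree zero. A solution is any other vertex whose two degrees differ. $\PPAD$ is the class of total $\mathsf{NP}$ search problems that reduce to $\EoL$.

\begin{definition}
An instance of $\CI$ has nodes $[n]$ and colours $[m]$. Circuits specify, for each node $v$, membership in a set $C_v\subseteq[m]$, a successor $s(v)\in[n]$, and a claimed colour $c(v)\in[m]$. Node $v$ is a \emph{leaf} if $s(v)\le v$. A solution is any of the following:
\begin{enumerate}[(1),nosep]
\item a colour in $C_1$;
\item a node $v$ that is not a leaf, together with a colour in $C_{s(v)}\setminus C_v$;
\item a leaf $v$ with $c(v)\notin C_v$.
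\end{enumerate}
$\CPLS$ is the class of total $\mathsf{NP}$ search problems that reduce to $\CI$.\footnote{In \cite{KT22} the nodes are arranged in levels and the leaves form the last level. Numbering the nodes level by level gives our form. Conversely, take $n$ levels, each a copy of $[n]$, let each leaf point to its own next copy, and give all colours to the non-leaves $v<i$ on level $i$.}
\end{definition}

The numbers $N,n,m$ may be exponentially large. To prove $\PPAD\cap\CPLS$-hardness, it suffices to reduce from the task of solving \emph{either} one of two given instances, one of $\EoL$ and one of $\CI$.

\subsection{Connection between two-team games and minmax optimization}\label{sec:connection}

Identify each player with the probability of her first action. Let $U$ be the sum of the payoffs on the coordination edges of $Y$ and of the payoffs to $Y$ on the zero-sum edges, minus the payoffs on the coordination edges of $X$. Up to terms she does not control, a player's utility is $U$ if she is in $Y$ and $-U$ if she is in $X$. The polynomial $U$ is multilinear and has degree at most two. Two teammates share a monomial only if they share a coordination edge. The Nash equilibria are the exact KKT points of $U$, where $X$ minimizes and $Y$ maximizes, and every $\eps$-KKT point is an $\eps$-Nash equilibrium.

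Conversely, if both teams are nonempty, every such polynomial arises in this way up to a constant (cf.~\cite{HMN24}). Put a monomial $\kappa uv$ on the edge $uv$, and a monomial $\kappa u$ on any edge from $u$ to the other team. When all players in the monomial use their first action, the edge pays $\kappa$ to its endpoints in $Y$ and $-\kappa$ to its endpoints in $X$.

\section{\texorpdfstring{$\PPAD\cap\CPLS$}{PPAD and CPLS}-hardness}

\begin{theorem}[Lower bounds of Theorems~\ref{thm:minmax} and~\ref{thm:games}]\label{thm:hard}
$\MM(1,1)$, even on smooth instances, and $\Team(1,1)$ are $\PPAD\cap\CPLS$-hard. $\Team(2,0)$ is $\CLS$-hard.
\end{theorem}

Think of the min-variable $x$ as time, and watch the profile $y\mapsto f(x,y)$ evolve. To avoid KKT points, it is enough to start with a single falling peak, end with a single rising peak, and never let a local extremum come to rest. This is impossible, since KKT points exist. We construct an evolution that breaks the rules only at solutions of the two given instances.

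\paragraph{Stage I.} We describe the evolution as a sequence of rewriting moves on words. The two instances together let us erase a small pattern that legal moves cannot erase. We use this to adjust the heights in a long oscillation, and we then use $\EoL$ again to give the oscillation an extra period. The extra period turns a falling peak into a rising one.

\paragraph{Stage II.} We convert the moves into a smooth function on the square.

\paragraph{Stage III.} We approximate any smooth function by the difference of the values of two linear programs, and let the players solve these programs over zero-sum edges.

\subsection{Stage I: from two search problems to word rewriting}

Fix an instance of $\EoL$ and an instance of $\CI$. A \emph{letter} is an integer. Odd letters are \emph{rising} and even letters are \emph{falling}. A \emph{move} on a word does nothing, or does one of the following to consecutive letters:
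\begin{itemize}[nosep]
\item \emph{insert} or \emph{delete}: $ac\to abc$ or $abc\to ac$, where $b$ lies weakly between $a$ and $c$;
\item \emph{replace}: $abc\to ab'c$.
\end{itemize}
A replacement is a \emph{push} if $b'\equiv b\pmod 2$, it goes in the direction of $b$ (that is, $b'\ge b$ if $b$ is rising and $b'\le b$ if $b$ is falling), and no neighbour of the other parity lies between $b$ and $b'$. Every other replacement is \emph{illegal}. These notions are invariant under reading words backwards and under the map $h\mapsto1-h$ on letters.

\begin{definition}
A \emph{derivation} $w\Rightarrow w'$ is a sequence of moves from $w$ to $w'$ such that:
\begin{enumerate}[(i),nosep]
\item the number of moves, the word lengths and the absolute values of the letters are exponentially bounded;
\item given $t$ and $k$, one can compute in polynomial time the $t$-th move, the length of the $t$-th word, and its $k$-th letter;
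\item given the index of an illegal move, one can compute in polynomial time a solution to one of the two instances.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:stage1}
There are a falling letter $a$, a rising letter $a'$ and a letter $\bot<a,a'$ such that $\bot\,a\,\bot\Rightarrow\bot\,a'\,\bot$.
\end{lemma}

Moves never touch the first or last letter, so a derivation can be applied inside a longer word. We can also concatenate exponentially many derivations $w_i\Rightarrow w_{i+1}$ that are computable given $i$: pad them with idle moves to a common length, and divide $t$ by that length. All our derivations nest such loops to constant depth, and the word at the start of each iteration is explicit. This ensures (i) and (ii). We point out illegal moves where they occur.

\begin{claim}[Zigzags]\label{clm:zigzag}
If $u\equiv v\pmod 2$ and the sequence $a,v,u,c$ is weakly monotone, then $ac\Rightarrow auvc$ and $auvc\Rightarrow ac$.
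\end{claim}
\begin{proof}
By the two symmetries, assume that $a\le v\le u\le c$ and that $u,v$ are falling. In one direction, insert $u$ twice and push the second copy down to $v$. In the other, push $u$ down to $v$ and delete both copies.
\end{proof}

The $\EoL$ instance enters only through the next claim. It lets us appear to create or destroy a token just by passing tokens between adjacent bins.

\begin{claim}[Counting]\label{clm:count}
Let $R=N^2$ and $\kappa\in\{1,3\}$. There is a polynomial-time computable table of numbers $\nu(r,v)\in\{1,2,3,4\}$, for $0\le r\le R$ and $v\in[N]$, with the following properties.
\begin{enumerate}[(a),nosep]
\item $\nu(0,v)=2$ for all $v$.
\item Row $r+1$ equals row $r$, or is obtained from it by moving one unit between two adjacent columns. These columns are computable from $r$.
\item $\nu(R,1)=\kappa$, and $\nu(R,v)=2$ for every $v>1$ that is not a solution of $\EoL$.
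\end{enumerate}
\end{claim}
\begin{proof}
For $\kappa=3$, first reverse all edges. Put two tokens in each bin $v\in[N]$, and spend $N$ rounds on each $u=1,\dots,N$ in turn. If $u$ has an outgoing edge, carry one token from $u$ to the head of that edge, one bin per round. Let $\nu(r,v)$ be the content of bin $v$ after $r$ rounds. It equals $2$, minus one if the token leaving $v$ has departed, plus one if the token destined for $v$ has arrived, plus one if a token is currently passing through $v$. Each term is computable from $r$ and $v$, and (a)--(c) follow.
\end{proof}

The next claim is the heart of the construction, and the only place where $\CI$ is used.

\begin{claim}[Erasing]\label{clm:erase}
Let $l<b\le-2$ and $1\le A<H$, where $b$ is falling and $l,A,H$ are rising. Then
\[
l\;H\;\;b\;A\;(-1)\;0\;\;l\;H\ \Rightarrow\ l\;H .
\]
\end{claim}
\begin{proof}
For $S\subseteq[m]$ define the \emph{block}
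\[
\blk S=b\;A\;(-1)\;c_1\cdots c_m\;l\;H,\qquad
c_y=\begin{cases}A+1&\text{if }y\in S,\\ 0&\text{otherwise,}\end{cases}
\]
and let $[S]$ consist of $2N$ copies of $\blk S$. All words in this proof begin with $l\,H$, which we omit from the notation. Thus every block is preceded by $l\,H$. By Claim~\ref{clm:zigzag}, we can move in both directions along the chain
\begin{equation}\label{eq:chain}
l\,H\ \Leftrightarrow\ l\,H\,l\,H\ \Leftrightarrow\ l\,H\;b\;(A+1)\;l\,H\ \Leftrightarrow\ l\,H\;b\;A\;(-1)\;(A+1)\;l\,H .
\end{equation}
We derive five rules. They apply to any sets with polynomial-time membership tests. The first three are stated for $\blk S$, and hold for $[S]$ by repetition.

\emph{Drop: $\blk S\Rightarrow\blk{S'}$ if $S'\subseteq S$.} Push $c_y$ down to $0$ for each $y\in S\setminus S'$. The only possible rising neighbours are $-1$ and $l$, and both are negative.

\emph{Create: any $\blk S$ can be inserted before or after any block.} Follow \eqref{eq:chain} forwards, duplicate $A+1$ to obtain $\blk{\{1,\dots,m\}}$, and drop.

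\emph{Remove: $\blk S$ can be removed, given some $y\in S$.} Drop to $\blk{\{y\}}$, delete the zeros, and follow \eqref{eq:chain} backwards.

\emph{Merge: $[S][S]\Rightarrow[S]$.} It suffices to derive $\blk S^{2N}\Rightarrow\blk S^{2N-1}$ and apply this $2N$ times. Group the blocks into $N$ bins of two. Pad each bin to the length of four blocks by repeating its last letter. Now follow the table of Claim~\ref{clm:count} with $\kappa=1$, so that bin $v$ holds $\nu(r,v)$ blocks after round $r$. Moving a block between adjacent bins only requires deleting their padding and inserting it elsewhere. After round $R$, overwrite each bin $v>1$ that has $\nu(R,v)\ne2$, letter by letter, with a padded bin of two blocks. These moves may be illegal, but then $v$ is a solution of $\EoL$. Finally, delete the padding.

\emph{Swap: $[S][E]\Rightarrow[E][S]$.} Write $E_y=E\cap\{1,\dots,y\}$. First create $[S]$ on the right. Then, for $y=1,\dots,m$, derive
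\[
[S\cup E_{y-1}]\,[E]\,[S]\ \Rightarrow\ [S\cup E_y]\,[E]\,[S].
\]
If $y\notin E$, there is nothing to do. If $y\in E$, remove $[E]$ using $y$, drop to $[S][S]$, merge to $[S]$, and create $[S\cup E_y][E]$ in front. At the end we have $[S\cup E][E][S]$. Drop to $[E][E][S]$ and merge.

\smallskip
We now prove the claim. Duplicating the letter $0$ turns the given word into $\blk\emptyset$, and creating blocks turns this into $[\emptyset]$. Overwrite it with $[C_1]$. Any letter that changes reveals a solution of type (1). Create further blocks to obtain $[C_1][C_2]\cdots[C_n]$. For $v=1,\dots,n$ we then derive
\[
[C_v][C_{v+1}]\cdots[C_n]\ \Rightarrow\ [C_{v+1}]\cdots[C_n]
\]
as follows. If $v$ is a leaf, overwrite $[C_v]$ with $[C_v\cup\{c(v)\}]$ and remove it. A letter changes during the overwriting only if $v$ is a solution of type (3). If $v$ is not a leaf, swap $[C_v]$ to the right until it is next to $[C_{s(v)}]$, overwrite it with $[C_{s(v)}]$, and merge. The overwriting consists of pushes, except at colours in $C_{s(v)}\setminus C_v$, which give solutions of type (2). After $v=n$, only the initial $l\,H$ remains.
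\end{proof}

For an integer $\alpha\ge1$, the \emph{peak} of \emph{amplitude} $\alpha$ is the rising letter $2\alpha+1$, and the \emph{pit} of amplitude $\alpha$ is the falling letter $-2\alpha$. The map $h\mapsto1-h$ exchanges them. In a word of alternating peaks and pits, pushes can increase any amplitude. The next claim lets us decrease an amplitude, at a small cost to the preceding one.

\begin{claim}[Lowering]\label{clm:lower}
Consider five alternating peaks and pits with amplitudes $\alpha_1,\dots,\alpha_5$, where $\alpha_1>\alpha_3$ and $\alpha_2>\alpha_4$. For any $1\le\alpha'\le\alpha_4$, there is a derivation that changes the amplitudes to $\alpha_1,\alpha_2,\alpha_3+1,\alpha',\alpha_5$.
\end{claim}
\begin{proof}
By symmetry, assume that the word is $P\,H\,b\,A\,Z$ with pits $P,b,Z$ and peaks $H,A$. Put $A'=2\alpha'+1$, $l=b-1$ and $b'=b-2$. Then $P\le b'<l$ and $A'\le A<H$. We derive
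\begin{align*}
P\,H\,b\,A\,Z
&\ \Rightarrow\ P\,H\;l\,H\;b\,A\,(-1)\;A'\,Z\\
&\ \Rightarrow\ P\,H\;l\,H\;b\,A\,(-1)\,0\;b'\,A'\,Z\\
&\ \Rightarrow\ P\,H\;l\,H\;b\,A\,(-1)\,0\;l\,H\;b'\,A'\,Z\\
&\ \Rightarrow\ P\,H\;l\,H\;b'\,A'\,Z\ \Rightarrow\ P\,H\,b'\,A'\,Z .
\end{align*}
The first step creates two zigzags. The second inserts $0$ twice and pushes the second copy down to $b'$. The third inserts $l$ twice and pushes the second copy up to $H$. The fourth is Claim~\ref{clm:erase}, and the last removes a zigzag.
\end{proof}

A \emph{period} $\tau(\alpha)$ is a peak followed by a pit, both of amplitude $\alpha$. If $\alpha_1>\alpha_2>\alpha_3+1$ and $1\le\alpha'\le\alpha_3$, then for any peak $Z$,
\begin{equation}\label{eq:period}
\tau(\alpha_1)\,\tau(\alpha_2)\,\tau(\alpha_3)\,Z\ \Rightarrow\ \tau(\alpha_1)\,\tau(\alpha_2+1)\,\tau(\alpha')\,Z .
\end{equation}
To see this, lower the third pit and then the third peak by Claim~\ref{clm:lower}, and push the second peak up.

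\begin{proof}[Proof of Lemma~\ref{lem:stage1}]
Let $D=R+3$ and $o_v=4(N-v)+1$ for $v\in[N]$. Define \emph{levels} $e_0>e_1>\dots>e_{2N+3}$ to be
\[
4N+4,\quad 4N+3,\quad 4N+2,\qquad o_1+2,\ o_1+1,\quad\dots,\quad o_N+2,\ o_N+1,\qquad 1 .
\]
With $k=4N+7$, define letters $z_j$ and $z_j'$ by
\[
z_0\cdots z_k=\tau(e_0D)\cdots\tau(e_{2N+3}D),\qquad
z'_0\cdots z'_k=\tau(e_0D+R)\cdots\tau(e_{2N+3}D+R).
\]
For $1\le j\le k$ let $x_j=z_{j-1}-\sgn(z_{j-1})$. This letter has the parity of $z_j$ and lies on the other side of zero. Since $R<D$,
\begin{equation}\label{eq:nested}
|x_j|\le|z_{j-1}|\le|z'_{j-1}|\quad(j\ge1),\qquad\quad |z_j|\le|z'_j|\le|x_{j-1}|\quad(j\ge2).
\end{equation}
Let $\bot=-2(e_0+1)D$, which is below all these letters. We derive
\[
\bot\,x_1\,\bot\ \Rightarrow\ \bot\;z_2\cdots z_k\;x_k\cdots x_1\;\bot\ \Rightarrow\ \bot\;z'_0\cdots z'_k\;x_k\cdots x_1\;\bot\ \Rightarrow\ \bot\,z'_0\,\bot .
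\]
This proves the lemma, because $x_1$ is falling and $z_0'$ is rising.

For the first part, create the zigzag $z_2x_2$ between $\bot$ and $x_1$. Then create $z_jx_j$ between $z_{j-1}$ and $x_{j-1}$, for $j=3,\dots,k$. For the third part, remove the zigzags $z'_jx_j$ for $j=k,\dots,1$. In each case \eqref{eq:nested} and the choice of $\bot$ give the monotonicity required by Claim~\ref{clm:zigzag}.

The second part has to add one period. The word $z_2\cdots z_k$ consists of two leading periods, then $N$ bins of two periods each, and one last period. Pad each bin to eight letters by repeating its last letter. We follow the table of Claim~\ref{clm:count} with $\kappa=3$ and maintain this invariant. After round $r$, bin $v$ holds periods of levels $o_v+\nu(r,v),\dots,o_v+1$. The three other periods keep their levels, and a period of level $e$ has amplitude $eD+r$. In particular, the levels strictly decrease from left to right.

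If no unit moves in round $r+1$, push all amplitudes up by one. Otherwise a unit moves between two adjacent bins. The levels of the periods in these two bins must then change from one strictly decreasing list to another of the same length. Delete the padding of these bins and of the at most two bins before them. Push each period of the list up to the larger of its old and new levels. The levels still strictly decrease.

Now go through the list from right to left, and use \eqref{eq:period} to lower each period to amplitude $eD+r$, where $e$ is its new level. When a period is treated, the previous application has added at most one to its amplitude and nothing to the two periods before it. As $D\ge3$, the hypotheses of \eqref{eq:period} hold. The only lasting side effect is that the period just before the list gains one unit of amplitude. Restore the padding and push all other periods up by one. This restores the invariant.

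After round $R$, overwrite each bin $v>1$ that has $\nu(R,v)\ne2$ with the content it would have if $\nu(R,v)=2$. An illegal move here reveals the solution $v$. Delete the padding. The levels are now $4N+3,\,4N+2,\,4N,\,e_3,\dots,e_{2N+3}$. Pushing the first three periods up to levels $e_0,e_1,e_2$ gives $z'_0\cdots z'_k$.
\end{proof}

\subsection{Stage II: from word rewriting to minmax}

\begin{lemma}\label{lem:stage2}
From the derivation of Lemma~\ref{lem:stage1}, one can construct in polynomial time a smooth instance of $\MM(1,1)$ in which every solution reveals an illegal move.
\end{lemma}

\begin{proof}
\emph{Words of fixed length.} Append at least one copy of $\bot$ to every word, so that all words have positions $0,\dots,K$. A \emph{slide} replaces a letter that lies weakly between its neighbours by another such letter. An insertion is simulated by slides: working from right to left, copy each letter of the suffix into the next position, and then put the new letter in place. A deletion is simulated by the reverse sequence. Using further slides, we may start from $\bot\,a\cdots a\,\bot$ and end with $\bot\,a'\cdots a'\,\bot$. Add an idle step at both ends. Every step is now idle, a push, a slide, or an illegal move of the derivation, and the words remain locally computable.

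\emph{Tracks.} Give step $s=0,1,\dots$ the time interval $[3s,3s+3]$, and let $T$ be the total time. For a letter $b$, put
\[
\theta_b(t)=(4T+2)\,b+\begin{cases}2t&\text{if $b$ is rising,}\\-2t&\text{if $b$ is falling.}\end{cases}
\]
If $b>c$ then $\theta_b\ge\theta_c+2$ on $[0,T]$. For each position $k$ we define a continuous piecewise linear \emph{track} $h_k(t)$. During a step in which position $k$ keeps the letter $b$, let $h_k=\theta_b$. If step $s$ changes $b$ to $b'$ by a push or an illegal move, interpolate linearly between $\theta_b(3s)$ and $\theta_{b'}(3s+3)$. If it does so by a slide, interpolate linearly through
\[
\theta_b(3s),\qquad\theta_b(3s+1)+e(b),\qquad\theta_{b'}(3s+2)+e(b'),\qquad\theta_{b'}(3s+3).
\]
Here $e(\cdot)$ is $1$ on the letter of the lower neighbour, $-1$ on the letter of the higher neighbour, and $0$ otherwise.

Outside illegal steps, on each unit time interval every track is \emph{up} (slope at least $1$), \emph{down} (slope at most $-1$), or \emph{free}. A track is free exactly in the middle third of a slide. It then lies between its two neighbouring tracks, at distance at least $1$ from each. Two further properties follow from the definitions of pushes and slides:
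\begin{itemize}[nosep]
\item a track is never up on one unit interval and down on an adjacent one;
\item on each unit interval, two neighbouring tracks are both up, both down, or stay at distance at least $1$.
\end{itemize}

\emph{The function.} Define $g$ on $[0,T]\times[0,K]$ by $g(t,k)=h_k(t)$, interpolating linearly in the second variable $y$. Let the integer $\Lambda\ge2$ bound the absolute slopes of all tracks, and let $r=1/(16\Lambda)$. Consider an axis-parallel square $Q$ of side $2r$ in this rectangle, whose time range $J$ meets no illegal step. We claim that on $Q$, one of $\partial_tg$ and $\partial_yg$ has constant sign and absolute value at least $1/2$ wherever it exists. Note that the difference of two tracks varies by at most $1/4$ over $J$.

Suppose that $Q$ meets a line $y=k$. If track $k$ is up throughout $J$, then $\partial_tg\ge(1-2r)-2r\Lambda\ge1/2$ on $Q$. The case where it is down throughout is symmetric. Otherwise it is free at some time in $J$, and the claim holds for $\partial_yg$. Now suppose that $Q$ lies between the lines $y=k$ and $y=k+1$. If these two tracks are both up or both down throughout $J$, the claim holds for $\partial_tg$. Otherwise they are at distance at least $1$ at some time in $J$, and it holds for $\partial_yg$.

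Let $f$ be the spline of $g$ of mesh $r/2$, on the domain $[r,T-r]\times[r,K-r]$. It can be evaluated in polynomial time, and its gradient has an exponentially bounded Lipschitz constant. We minimize over $t$, maximize over $y$, and take $\eps=1/4$. Rescaling the domain to the unit square multiplies the partial derivatives by factors of at least $1$, so we may argue before rescaling.

Take a point $(t,y)$ of the domain, let $Q$ be the square of side $2r$ centred at it, and suppose that its time range meets no illegal step. By (S), the bounds on the derivatives of $g$ on $Q$ hold for $f$ at $(t,y)$.
\begin{itemize}[nosep]
\item If $(t,y)$ is an interior point, one partial derivative has absolute value at least $1/2$.
\item If $r<t<T-r$ and $y\in\{r,K-r\}$, then $Q$ meets track $0$ or track $K$. These are never free, so $|\partial_tf|\ge1/2$.
\item If $t=r$, the word is $\bot\,a\cdots a\,\bot$. For $y\le1-r$ we have $\partial_yf\ge2$, and for $y\ge K-1+r$ we have $\partial_yf\le-2$. For all other $y$, the down tracks $1,\dots,K-1$ have total weight at least $1-2r$ on $Q$, so $\partial_tf\le-1/2$.
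\item If $t=T-r$, the same holds with $\partial_tf\ge1/2$ in the last case, since $a'$ is rising.
\end{itemize}
In no case is $(t,y)$ an $\eps$-KKT point. Hence the time coordinate of every $\eps$-KKT point is within $r$ of an illegal step.
\end{proof}

\subsection{Stage III: from minmax to two-team games}

\begin{lemma}\label{lem:stage3}
For fixed $d_1,d_2$, smooth instances of $\MM(d_1,d_2)$ reduce to $\Team(d_1,d_2)$.
\end{lemma}

Let $(f,\eps,L)$ be the instance and $d=d_1+d_2$. We use the one-sided Huber function
\[
\phi(a)=\min_{0\le s\le1}\big\{s^2/2+(a-s)_+\big\}=
\begin{cases}0&a\le0,\\ a^2/2&0\le a\le1,\\ a-1/2&a\ge1.\end{cases}
\]
It is convex, and both $\phi$ and $\phi'$ are $1$-Lipschitz. A \emph{Huber circuit} with input $p\in\R^d$ has gates $z_i=\phi(a_i(p,z_1,\dots,z_{i-1}))$ and output $F(p)=o(p,z)$, where the functions $a_i$ and $o$ are affine with rational coefficients.

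\begin{claim}\label{clm:huber}
One can compute in polynomial time a Huber circuit with $\|\nabla F-\nabla f\|_\infty\le\eps/2$ on $[0,1]^d$.
\end{claim}
\begin{proof}
Let $\rho=2^{-J}$, and let $g$ be $f$ rounded to a multiple of $\rho^2$. With the spline of mesh $\rho$, put $F(p)=\hat g\big(2\rho\mathbf 1+(1-4\rho)p\big)$. This uses only grid points inside the cube. By (S), $\|\nabla F-\nabla f\|_\infty=O\big(\rho(1+L+\|\nabla f(0)\|)\big)$, so a polynomially large $J$ suffices. We show how to compute $F$ exactly on the cube.

We have $z_+^2=2B^2\phi(z/B)$ for $z\le B$. Hence we can compute squares, products and the function $\beta$ on exponentially bounded arguments. The function $\step(z)=\phi(2z)-\phi(2z-1)$ takes values in $[0,1]$, equals $0$ for $z\le0$, and equals $1$ for $z\ge1$. Boolean gates are simulated by $1-u$ and $\step(u+v-1)$. They take values in $[0,1]$ even on fractional inputs.

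Split the sum defining $\hat g$ according to $q\bmod4$. Each of the $4^d$ parts has at most one nonzero term. Consider one coordinate $s\in[2,2^J-2]$, measured in grid units, and one residue $c\in\{0,1,2,3\}$. Start with $u=(s-c)/4$, and for $j=J-1,\dots,0$ set
\[
b_j=\step\big(8(u-2^j)+9/2\big),\qquad u\gets u-2^jb_j .
\]
Call $q$ \emph{admissible} if $q=c+4k$ for an integer $0\le k<2^J$. If $|s-q|\le7/4$ for an admissible $q$, then initially $u=k\pm7/16$, and by induction the $b_j$ are the bits of $k$. Put
\[
\tilde q=c+4\sum\nolimits_j2^jb_j,\qquad
\omega=\beta(s-\tilde q)\cdot\Big(1-\step\big(2^{J+5}\textstyle\sum_jb_j(1-b_j)\big)\Big).
\]
If $\omega\ne0$, then each $b_j$ is within $2^{-J-4}$ of a bit, so $\tilde q$ is within $1/4$ of an admissible $q$. Then $|s-q|\le7/4$, so the bits are exact. It follows that $\omega=\sum_{q\equiv c}\beta(s-q)$ in all cases, and that the bits are correct whenever $\omega\neq0$. For each residue vector, evaluate a Boolean circuit for $g$ on these bits and multiply the resulting number by the $d$ weights $\omega$. The sum of these products is $F$.
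\end{proof}

\begin{claim}\label{clm:lp}
One can compute in polynomial time two linear programs
\[
P^\pm(p)=\min\{c^\pm\cdot\zeta\ :\ A\zeta\ge b,\ \xi=p\},
\]
where $\xi$ consists of $d$ coordinates of $\zeta$, with the following property. The convex functions $P^\pm$ are finite on $\R^d$, and any subgradients $\gamma^\pm\in\partial P^\pm(p)$ satisfy $\|\gamma^+-\gamma^--\nabla F(p)\|_\infty\le\eps/2$.
\end{claim}
\begin{proof}
Let $\Gamma\ge1$ bound the coefficients of the circuit in absolute value, and let $z_i(p)$ be the true gate values. Define weights backwards by $w_j=\Gamma+2\Gamma\sum_{i>j}w_i$, and put
\[
G^-(p)=w\cdot z(p),\qquad G^+(p)=G^-(p)+F(p).
\]
By the chain rule, $\nabla G^\pm$ are $L'$-Lipschitz on $\R^d$ for an exponentially bounded $L'$.

Suppose that a vector $z$ satisfies $z_i\ge\phi(a_i(p,z))$ for all $i$, and let $\Delta_i=z_i-z_i(p)$. Then $\Delta_i\ge-\Gamma\sum_{j<i}|\Delta_j|$, and so $\Delta_i\ge|\Delta_i|-2\Gamma\sum_{j<i}|\Delta_j|$. Summing with the weights gives $w\cdot\Delta\ge\Gamma\sum_j|\Delta_j|\ge|o(p,z)-F(p)|$. Therefore
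\begin{equation}\label{eq:relax}
w\cdot z\ge G^-(p)\qquad\text{and}\qquad w\cdot z+o(p,z)\ge G^+(p).
\end{equation}

Next we approximate a constraint $z\ge\phi(a)$ by the following constraints on new variables $t_0,\dots,t_M$. They are linear once the minima and the positive part are split.
\begin{equation}\label{eq:saw}
0\le t_0\le1,\quad\ 0\le t_k\le\min(2t_{k-1},2-2t_{k-1}),\quad\
z\ge\frac12\Big(t_0-\sum_{k=1}^M\frac{t_k}{4^k}\Big)+(a-t_0)_+ .
\end{equation}
Let $\psi(t)=t(1-t)$. If $t_k$ equals its upper bound, then $\psi(t_{k-1})=(t_k+\psi(t_k))/4$. Since $t+\psi(t)$ increases on $[0,1]$, the left side is at least the right side for every feasible $t_k$. Hence $\sum_kt_k/4^k\le\psi(t_0)$, with a deficit of at most $4^{-M}$ if every $t_k$ equals its upper bound. As $t_0-\psi(t_0)=t_0^2$, the system \eqref{eq:saw} implies $z\ge\phi(a)$, and it is satisfiable whenever $z\ge\phi(a)+4^{-M}$.

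Let $\zeta$ consist of a copy $\xi$ of the input, the gate values $z$, and the auxiliary variables. Impose \eqref{eq:saw} for each gate. Take the objective $w\cdot z$ for $P^-$ and $w\cdot z+o(\xi,z)$ for $P^+$; a constant term does not affect subgradients. By \eqref{eq:relax}, $P^\pm\ge G^\pm$. Setting $z_i=\phi(a_i(p,z))+4^{-M}$ gate by gate shows that $P^\pm\le G^\pm+\delta$ on $\R^d$, where $4^M\delta$ is exponentially bounded independently of $M$.

Finally, let $(P,G)$ be either pair, let $\gamma\in\partial P(p)$, and let $e$ be a unit vector. For $h>0$,
\[
h\,\gamma\cdot e\le P(p+he)-P(p)\le G(p+he)-G(p)+\delta\le h\,\nabla G(p)\cdot e+L'h^2/2+\delta .
\]
Taking $h=\sqrt{2\delta/L'}$ gives $\|\gamma-\nabla G(p)\|\le\sqrt{2L'\delta}$. This is at most $\eps/4$ for a polynomially large $M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stage3}]
Consider the Lagrangians
\[
\mathcal L^\pm(p,\zeta,\lambda,\gamma)=c^\pm\cdot\zeta+\lambda\cdot(b-A\zeta)+\gamma\cdot(p-\xi).
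\]
By Cramer's rule there is an exponentially bounded $B$ such that, for every $p\in[0,1]^d$, each program has an optimal primal-dual pair with all entries in $(-B,B)$. Restrict the entries of $\zeta$ and $\gamma$ to $[-B,B]$, and those of $\lambda$ to $[0,B]$. On separate copies of the variables, let
\[
U=\mathcal L^+(p,\zeta^+,\lambda^+,\gamma^+)-\mathcal L^-(p,\zeta^-,\lambda^-,\gamma^-).
\]
Team $X$ owns $\zeta^+,\lambda^-,\gamma^-$ and the min-variables of $p$. Team $Y$ owns $\zeta^-,\lambda^+,\gamma^+$ and the max-variables of $p$. The only monomials joining teammates are $p_i\gamma_i^-$ for each min-variable $p_i$ and $p_i\gamma^+_i$ for each max-variable $p_i$. After rescaling all variables to $[0,1]$, Section~\ref{sec:connection} gives an instance of $\Team(d_1,d_2)$.

Take a Nash equilibrium. For each sign, $(\zeta;\lambda,\gamma)$ is a saddle point of the restricted Lagrangian at $p$, because the Lagrangian is affine in each side's variables and the domains are boxes. The optimal primal-dual pair $(\zeta^*;\lambda^*,\gamma^*)$ is another saddle point. Saddle points are interchangeable, so $(\zeta^*;\lambda,\gamma)$ is one as well. Since $\zeta^*$ is interior, the Lagrangian at $(\lambda,\gamma)$ does not depend on $\zeta$. Thus $(\lambda,\gamma)$ is dual feasible, with value $\lambda\cdot b+\gamma\cdot p=P(p)$. Weak duality gives $P(p')\ge P(p)+\gamma\cdot(p'-p)$ for all $p'$.

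So $\gamma^\pm\in\partial P^\pm(p)$. By Claims~\ref{clm:huber} and~\ref{clm:lp}, $\nabla_pU=\gamma^+-\gamma^-$ is within $\eps$ of $\nabla f(p)$ in each coordinate. The players $p_i$ satisfy the exact KKT conditions for $U$, so $p$ is an $\eps$-KKT point of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Lemmas~\ref{lem:stage1} and~\ref{lem:stage2} prove the statement for $\MM(1,1)$, and Lemma~\ref{lem:stage3} transfers it to $\Team(1,1)$. The same lemma transfers the $\CLS$-hardness of $\MM(2,0)$ \cite{FGHS23} to $\Team(2,0)$.
\end{proof}

\section{\texorpdfstring{$\PPAD\cap\CPLS$}{PPAD and CPLS}-membership}

\begin{theorem}[Upper bounds of Theorems~\ref{thm:minmax} and~\ref{thm:games}]\label{thm:member}
$\MM(1,1)$ and $\Team(1,1)$ lie in $\PPAD\cap\CPLS$. $\Team(2,0)$ lies in $\CLS$, and $\Team(1,0)$ can be solved in polynomial time.
\end{theorem}

The statement about $\Team(2,0)$ is a special case of the $\CLS$-membership theorem of \cite{HMN24}, which covers all games in which $Y$ has no coordination edges. Membership of $\MM$ in $\PPAD$ is standard \cite{DSZ21}: if $\Pi$ is the projected gradient descent-ascent map with step size $1$ and $\|\Pi(p)-p\|\le\eps/(L+1)$, then $\Pi(p)$ is an $\eps$-KKT point or $(p,\Pi(p))$ is a violating pair. Also, $\MM(1,0)$ is solved by bisection on the derivative. It remains to reduce games to minmax problems, and to place $\MM(1,1)$ in $\CPLS$.

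\subsection{From two-team games to minmax}

\begin{lemma}\label{lem:game-to-minmax}
$\Team(d_1,d_2)$ reduces to smooth instances of $\MM(d_1,d_2)$.
\end{lemma}
\begin{proof}
Choose one endpoint of each coordination edge, and let $p$ collect the chosen variables. Add dummy variables if necessary. Let $u$ and $v$ be the other variables of $X$ and $Y$. Then $U(p,u,v)$ is affine in $u$ and affine in $v$. Put $U_\delta=U+\frac\delta2(\|u\|^2-\|v\|^2)$.

For each $p$, the function $U_\delta(p,\cdot,\cdot)$ has a unique saddle point $(u(p),v(p))$. It solves a $\delta$-strongly monotone affine variational inequality on a box. Hence it is Lipschitz in $p$, with a constant that is an exponentially bounded multiple of $1/\delta$. It can be computed exactly in polynomial time by convex quadratic programming \cite{KTK80}. Let $f(p)$ be the saddle value. By the saddle inequalities, $f(p')-f(p)$ lies between the values of $U(p',\cdot,\cdot)-U(p,\cdot,\cdot)$ at $(u(p'),v(p))$ and at $(u(p),v(p'))$. So $f$ is differentiable with $\nabla f(p)=\nabla_pU(p,u(p),v(p))$, and we obtain a smooth instance.

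If $p$ is a $\delta$-KKT point of $f$, then $(p,u(p),v(p))$ is a $\delta$-KKT point of $U$, and thus a $\delta$-Nash equilibrium. For a suitable $\delta$ of polynomial bit length, this yields an exact equilibrium.
\end{proof}

\subsection{\texorpdfstring{$\CPLS$}{CPLS}-membership of minmax in the plane}

We again treat $x$ as time. We follow a local maximum and a local minimum of the profile that move in opposite directions, and we run time forwards or backwards so that they approach each other. This requires them to be extremal over whole intervals. That is a $\mathsf{coNP}$ condition, and it is the source of the colours.

A \emph{configuration} gives each position $k$ in a finite ordered set an integer height $h_k$ and a sign, \emph{rising} or \emph{falling}. The heights are distinct, and here the signs are unrelated to parity. The two end positions hold the lowest and the highest height, and they never change. A \emph{step} is idle, or is one of the following.
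\begin{itemize}[nosep]
\item A \emph{flip} changes the sign of one position. It is legal if the height of that position lies between the heights of its neighbours.
\item A \emph{shift} changes one height in the direction of its sign, passing at most one other height. It is legal unless the position it passes is a neighbour of the opposite sign.
\end{itemize}
Legality is preserved if we invert all signs and also either negate all heights or reverse time.

\begin{claim}\label{clm:sweep}
From an instance of $\MM(1,1)$ one can construct configurations $0,\dots,T$ on the positions $-1,0,\dots,n+2$, joined by steps, such that the following hold.
\begin{enumerate}[(a),nosep]
\item The positions $-1$, $n+1$ and $n+2$ never change. They hold the lowest, second lowest and highest height, respectively, and $n+1$ is rising.
\item The positions $0,\dots,n$ are all falling at time $0$ and all rising at time $T$.
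\item All numbers are exponentially bounded. Each height, sign and step, including the position passed by a shift, is computable in polynomial time.
\item An illegal step yields a solution of the instance in polynomial time.
\end{enumerate}
\end{claim}
\begin{proof}
Take integers $n\ge40L/\eps$, $\mu=2(n+1)$ and $Q\ge40\mu n/\eps$. For $s,k\in\{0,\dots,n\}$, let $H(s,k)$ be the largest integer that is at most $Qf(s/n,k/n)$ and congruent to $2k$ modulo $\mu$. For $0\le s<n$, let $\sigma(s,k)$ be rising if $H(s+1,k)>H(s,k)$ and falling otherwise. Let $\sigma(-1,k)$ be falling and $\sigma(n,k)$ be rising. Give the three extra positions heights well outside the range of $H$.

Start with heights $H(0,\cdot)$ and signs $\sigma(-1,\cdot)$. For $s=0,\dots,n$, first flip the signs from $\sigma(s-1,\cdot)$ to $\sigma(s,\cdot)$, one position at a time. Then, if $s<n$, shift the positions one at a time from $H(s,k)$ to $H(s+1,k)$, stopping at every odd integer on the way. Pad with idle steps to make the schedule regular. The positions among $0,\dots,n$ that are at rest have even heights in distinct classes modulo $\mu$. So all heights are distinct, and a shift passes at most one height, whose position is determined by its class. This proves (a)--(c).

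For (d), let $p=(s/n,k/n)$ and $(u,v)=\nabla f(p)/\eps$. Unless we find a violating pair, the grid points around $p$ satisfy
\begin{equation}\label{eq:taylor}
\frac{n}{Q\eps}\big(H(s+\alpha,k+\alpha')-H(s,k)\big)=\alpha u+\alpha'v\pm\frac1{20}\qquad(\alpha,\alpha'\in\{-1,0,1\}).
\end{equation}

Suppose that $\sigma(s-1,k)\ne\sigma(s,k)$. By \eqref{eq:taylor}, $u\le1/20$ if $s>0$, and $u\ge-1/20$ if $s<n$. So the min-variable satisfies its $\eps$-KKT condition at $p$. If $p$ is not a solution, then either $v>1$ and $k<n$, or $v<-1$ and $k>0$. In both cases \eqref{eq:taylor} and (a) show that the height of $k$ lies between those of its neighbours, so the flip is legal.

Suppose that $0\le s<n$ and $\sigma(s,k)\ne\sigma(s,k+1)$. By \eqref{eq:taylor}, $|u|\le1/10$. If $p$ is not a solution, then $|v|>1$. In the units of \eqref{eq:taylor}, during the shifts from column $s$ to column $s+1$, position $k$ stays within $3/20$ of $0$ and position $k+1$ stays within $3/20$ of $v$. So neither passes the other.
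\end{proof}

\begin{definition}
A \emph{window} is a strictly increasing or strictly decreasing quadruple of positions $(p,i,j,q)$ such that:
\begin{enumerate}[label=(W\arabic*),start=0,nosep]
\item $h_p<h_j<h_i<h_q$;
\item $h_z\le h_i$ for all positions $z$ from $p$ to $j$;
\item $h_z\ge h_j$ for all positions $z$ from $i$ to $q$.
\end{enumerate}
Its \emph{gap} is $h_i-h_j$. It is \emph{shrinking} if $i$ is falling and $j$ is rising, and \emph{growing} if $i$ is rising and $j$ is falling. In both cases it is \emph{bad}.
\end{definition}

\begin{claim}\label{clm:window}
Consider a legal step from $h$ to $h'$, and a shrinking window $(p,i,j,q)$ of $h$ with gap $\Delta$. Then $h'$ has a shrinking window of gap at most $\Delta$, or one of $h,h'$ has a bad window of gap less than $\Delta$.
\end{claim}
\begin{proof}
We give a rule that outputs such a window. The positions $i$ and $j$ are local extrema, so they are not flipped. Also $h'_i\le h_i$ and $h'_j\ge h_j$. If the step reverses none of the comparisons in (W0)--(W2), output the same quadruple in $h'$.

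Otherwise the step exchanges two heights that are consecutive in sorted order. Negating heights and inverting signs turns our window into the shrinking window $(q,j,i,p)$. By this symmetry, we may assume that $i$ is exchanged with a position $l$, where $l=q$ or $l$ lies in the range from $p$ to $j$. By (W0), $l\ne p$. Also $l\ne j$. Indeed, any position strictly between $i$ and $j$ has its height between theirs, so if $l=j$ they would be neighbours of opposite signs.

\emph{Case 1: $l=q$.} Since $i$ cannot move up, $q$ moves down and is falling. Scan from $j$ in the direction of $q$, and let $r$ be the first position with $h'_r\notin[h_j,h_i]$. It exists, because the end positions hold the extreme heights.
\begin{itemize}[nosep]
\item If $h'_r>h_i$, output $(p,i,j,r)$ in $h'$.
\item If $h'_r<h_j$, then $r$ lies beyond $q$ by (W2). As $h'_q$ is the next height below $h_i$, the quadruple $(r,q,j,i)$ is a shrinking window of $h'$ with a smaller gap. Output it.
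\end{itemize}

\emph{Case 2: $l$ lies strictly between $p$ and $j$.} Then $h_l$ is the next height below $h_i$, and $h'_l>h'_i$. Scan the positions strictly between $i$ and $l$. If there are any, let $r$ be the lowest one.
\begin{itemize}[nosep]
\item If $r$ exists and $h_r<h_j$, then by (W2) the positions occur in the order $p,l,r,i$. Output $(r,i,j,q)$ in $h'$.
\item Otherwise, if $l$ is falling, then it is $i$ that moves. Output $(p,l,j,q)$ in $h'$.
\item Otherwise $l$ is rising. By legality it is not a neighbour of $i$, so $r$ exists and $h_j<h_r<h_l$. Write $\{p,j\}=\{e,e'\}$ so that $e,l,r,i,e'$ is monotone. Then $(e,l,r,i)$ is a window of $h$, and $(e',i,r,l)$ is a window of $h'$. Both have gap less than $\Delta$. Since $l$ and $i$ have opposite signs, one of the two is bad. Output it.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:cpls}
$\MM(1,1)$ reduces to $\CI$.
\end{lemma}
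\begin{proof}
We use the configurations of Claim~\ref{clm:sweep}. The colours are the positions.

\emph{Candidates.} A \emph{candidate} is a time $t$ together with a quadruple that meets all requirements of a bad window in configuration $t$, except possibly (W1) and (W2). This can be checked in polynomial time. Its colours are the positions that violate (W1) or (W2). For a shrinking candidate, \emph{its step} is the step from $t$ to $t+1$, and its potential is the pair $(\text{gap},T-t)$. For a growing candidate, its step is the reversed step from $t$ to $t-1$ with all signs inverted, and its potential is $(\text{gap},t)$.

The step always exists. Indeed, (W0) and (a) force $i\in\{0,\dots,n\}$, so by (b) no candidate is shrinking at time $T$ or growing at time $0$. When applied to a bad window whose step is legal, the rule of Claim~\ref{clm:window} lowers the potential in the lexicographic order.

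\emph{Nodes.} The rule makes at most one scan. The kind of scan, and where it starts, depend only on the candidate and its step. A \emph{node} is a candidate together with a record of a partial scan. The record consists of the interval scanned so far and, in Case~2, a position of that interval that is claimed to be the lowest. In Case~1 it claims that all scanned heights lie in $[h_j,h_i]$, and the scan is finished when the next position has its height outside that range. The colours of the node are those of its candidate, together with the scanned positions that contradict the record.

Call a position \emph{named} if it is one of $p,i,j,q$, an end position, the claimed lowest position, the next position to be scanned, the position changed by the step, one of its neighbours, or the position it passes. Use the first of the following cases that applies.
\begin{enumerate}[nosep]
\item If the step is illegal, the node is a leaf with an arbitrary claimed colour.
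\item If a named position is a colour, the node is a leaf that claims this colour.
\item If the scan is unfinished, the successor scans one more position and updates the record. This creates no new colour.
\item Otherwise, the successor is the output of the rule, with an empty record.
\end{enumerate}
To justify the last case, delete the colours of the node from both configurations of its step. All named positions survive, so the step remains legal. In the shortened configurations the candidate is a bad window, and the record gives the correct result of the scan. By Claim~\ref{clm:window}, the rule is defined and outputs a bad window of a shortened configuration, with smaller potential. In the full configuration this output is a candidate, and its colours are among the deleted positions. So the successor has no new colour.

\emph{Starting the search.} Add nodes $(z,i)$ for $0\le i\le z\le n$. The colours of $(z,i)$ are the positions among $0,\dots,z$ that are higher than $i$ at time $0$. The first node $(0,0)$ has no colours. For $z<n$, the successor of $(z,i)$ is $(z+1,i')$, where $i'$ is the higher of $i$ and $z+1$. The successor of $(n,i)$ is the shrinking candidate $(-1,i,n+1,n+2)$ at time $0$, with an empty record. None of these successors has a new colour.

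Number the starting nodes first, by increasing $z$. Number the other nodes by decreasing potential, and then by increasing length of the scan. Unused numbers are leaves that have all colours. Every successor defined above has a larger number than its node. Hence the only possible solutions are leaves with an illegal step, and by (d) each of these solves the given instance.
\end{proof}

Lemmas~\ref{lem:game-to-minmax} and~\ref{lem:cpls} complete the proof of Theorem~\ref{thm:member}. Together with Theorem~\ref{thm:hard}, this proves Theorems~\ref{thm:minmax} and~\ref{thm:games}.

\section{Open Problems}

\begin{itemize}
\item Which other problems are complete for $\PPAD\cap\CPLS$? Problems in $\PPAD$ that have resisted both $\PPAD$-hardness and $\CLS$-membership are natural candidates. The proof of Lemma~\ref{lem:cpls} suggests looking for a potential argument whose invariant is a $\mathsf{coNP}$ property.
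\item Our games have payoffs of exponential magnitude. Does finding an exact equilibrium remain $\PPAD\cap\CPLS$-hard, with one coordination edge per team, when all payoffs lie in $\{-1,0,1\}$?
\end{itemize}

\end{document}
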